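# Resolution of singularities preserving monomial and reductive conical singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bierstone and Vera Pacheco resolved pairs in characteristic zero by smooth admissible blow-ups that preserve the semi-snc locus. We prove the same statement for every open set of monomial singularities. This covers arbitrary unions of coordinate subspaces, together with arbitrary monomial subschemes. Allowing general blow-ups and root stacks, we treat all singularities modelled on reductive cones, including ADE, quotient and determinantal singularities. No new singularity types are created. An arrangement of four planes shows that reductivity cannot be omitted.

## 1. Introduction

Throughout, $k$ is a field of characteristic zero.

### Known results

Szabó [Sz] showed that a divisor on a smooth variety has a log resolution preserving its simple normal crossings (snc) locus; see also [BM, BDMV]. Answering a question of Kollár [Ko], Bierstone and Vera Pacheco [BV1] extended this to *semi-snc* pairs, which are locally
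$$X=(x_1\cdots x_p=0),\qquad D=\sum\alpha_i(y_i=0)|_X .$$
Their morphism is a composite of blow-ups with smooth admissible centres. The strongest later results known to me are the following.

* In [BV2] the theorem is extended to *stable-snc* pairs, whose components are smooth and mutually transverse. For general unions of coordinate subspaces, [BV2, Example 1.10] shows that one cannot preserve the good locus of every intermediate model. The authors remark that a weaker result may hold.
* Włodarczyk [W2] resolves singularities while preserving a toroidal locus.
* Normal crossings can be preserved functorially if one allows Deligne–Mumford stacks [BB, W3, AT, BBB]. The paper [W3] includes non-reduced normal crossings.
* The general principle of [AT] applies to open classes that are closed in the level sets of a resolution invariant. For the usual weighted invariant this already fails for $D_4$. The hypersurface $x^2+y^2z+tz^3=0$ has invariant $(2,3,3)$ along the whole $t$-axis, but changes type at $t=0$.

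### New results

A *configuration* $\mathbf X=(X;Z_1,\dots,Z_m)$ is a separated scheme or Deligne–Mumford stack of finite type over $k$, with a list of closed subschemes or substacks. If $X'\to X$ is an isomorphism over an open set $U$, then $Z_i'$ denotes the schematic closure of $Z_i\cap U$ in $X'$.

A configuration of schemes is *monomial* at a closed point if a Zariski neighbourhood embeds in a smooth variety with regular parameters in which the ideals of $X$ and all $Z_i$ are generated by monomials.

**Theorem A.** *Let $X$ be a reduced scheme, and let $\mathbf X$ be monomial on a dense open set $U$. There is a composite $f:X'\to X$ of blow-ups with smooth admissible centres lying over $X\setminus U$, whose exceptional divisors $H_j$ satisfy $X'\setminus U=\bigcup H_j$, with the following property. Every closed point of $X'$ has a Zariski neighbourhood embedded in a smooth variety with coordinates $(x_1,\dots,x_n,u_1,\dots,u_r)$ such that:*

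1. *$X'$ and the $Z_i'$ are defined by monomials in $x$, the same monomials that define $X$ and the $Z_i$ at some point of $U$;*
2. *the $H_j$ through the point are cut out by distinct coordinates $u_a$.*

Theorem A contains the main theorem of [BV1] (see §7.3). It also supplies the weaker result left open in [BV2]. New cases include the three coordinate axes in $\mathbb A^3$, products of snc hypersurfaces, all other unions of coordinate subspaces, and arbitrary non-reduced monomial $Z_i$.

For the second theorem, a *cone* is a finitely generated graded algebra $A=\bigoplus_{n\ge0}A_n$ with $A_0=k$, together with homogeneous ideals $\mathfrak a_1,\dots,\mathfrak a_m$. Unit ideals are allowed. Let $\mathfrak g=\bigoplus\mathfrak g_n$ be the Lie algebra of derivations preserving each $\mathfrak a_i$. Let $G$ be the algebraic group of graded automorphisms preserving each $\mathfrak a_i$, so that $\operatorname{Lie}G=\mathfrak g_0$.

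The cone is *reductive* if $\mathfrak g_n=0$ for $n<0$ and $G^0$ is reductive. A point of $\mathbf X$ has *type* $(A,r)$ if $\mathbf X$ is étale locally isomorphic there to
$$(\operatorname{Spec}A\times\mathbb A^r;\ V(\mathfrak a_i)\times\mathbb A^r)$$
at the origin.

**Theorem B.** *Let $U\subset X$ be a dense open set, each of whose points has type $(A,r)$ for some reductive cone $A$ and some $r$. There is a composite $X'\to X$ of blow-ups and root constructions, all centred outside $U$, and there are effective Cartier divisors $H_j$ with $X'\setminus U=\bigcup H_j$, such that:*

1. *every point of $(X';Z_i')$ has the type $(A,r)$ of some point of $U$;*
2. *the local isomorphism can be chosen so that the $H_j$ through the point are pulled back from distinct coordinate hyperplanes of $\mathbb A^r$.*

Here $X$ may be non-reduced. The hypothesis holds for étale locally monomial singularities, and in particular for normal crossings. For $k$ algebraically closed it also holds for:

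* isolated quasi-homogeneous hypersurface singularities, including ADE;
* quotient singularities;
* generic determinantal singularities;
* hyperplane arrangements;
* products of these with each other and with smooth varieties.

These claims are verified in §3.3. Roots are necessary in Theorem B because of the pinch point [Ko]. Section 8 shows that reductivity cannot be omitted.

Unlike the results quoted above, our constructions are not claimed to be functorial. The centres in Theorem A may meet the good locus of an intermediate model, which is unavoidable by [BV2, Example 1.10].

**Method.** We treat the strata of $U$ in order of increasing dimension. Along a stratum, the weighted normal cone is described by a $G$-torsor, which we extend over a modification of the closure of the stratum. One blow-up realizes this extension as a normal cone. An Euler vector field then shows that the new space is formally isomorphic to that cone. The ingredients are classical: Kirwan's desingularization, Abhyankar's lemma, dilatations, Poincaré–Dulac linearization, and elementary transformations of vector bundles.

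## 2. Conventions and quoted results

Points are $\bar k$-points, and completed local rings are taken over $\bar k$. Derivations and isomorphisms of configurations respect the ideal of each $Z_i$. An étale map of configurations pulls each $Z_i$ back to the corresponding $Z_i$.

Two points are *equivalent* if their completed local configurations are isomorphic. They then have a common étale neighbourhood, by the proof of [Ar, Corollary 2.6]. Indeed, approximate the isomorphism modulo $\mathfrak m^2$, subject to the equations saying that each ideal maps into its counterpart. The induced maps on completed quotients are surjections between isomorphic Noetherian rings, hence isomorphisms. A *chart* is a pair of étale maps of configurations $X\leftarrow\Omega\to\operatorname{Spec}A\times\mathbb A^r$.

A *boundary* is a finite list of effective Cartier divisors $H_j$. On a smooth stack it is *regular* if, at each point, the equations of the $H_j$ through that point form part of a regular system of parameters.

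When we blow up a connected smooth centre $C$, we transform the boundary as in [Te]. We pull back each $H_j$, subtract the exceptional divisor if $C\subset H_j$, and append the exceptional divisor to the list. The centre is *admissible* if the $H_j$ not containing $C$ restrict to a regular boundary on $C$. In a local embedding, this is the usual snc condition with respect to the exceptional divisor. These notions are compatible with restriction to an integral closed substack that contains $C$ and lies in no $H_j$.

We use the following results.

**(R1)** [Te, Theorems 1.1.6 and 1.1.13]. Let $B$ be an integral stack with boundary. Let $S$ be a smooth dense open substack on which the boundary is regular. A sequence of blow-ups with smooth centres outside $S$ makes $B$ smooth and the boundary regular.

**(R2)** If $B$ is a scheme, the centres in (R1) can be taken admissible.

To see this, first make $B$ smooth by admissible blow-ups over its singular locus [BV2, Theorem 2.3]. Then embed $B$ in the total space of $\bigoplus\mathcal O(H_j)$ by the canonical sections, so that the boundary is induced by an snc divisor. Now apply [Hi, Ch. I, Theorem $\mathrm I_2^{N,n}$]. That theorem makes a subvariety smooth and normal crossings with a given snc divisor. Its centres are admissible, lie in the subvariety, and avoid a given dense open set on which the conclusion already holds. Compare [BV2, Theorem 1.16].

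**(R3)** Principalization [Hi, W1]. Let $I\ne0$ be an ideal on a smooth integral scheme with regular boundary. After admissible blow-ups over $V(I)$, the pull-back of $I$ is a monomial in the newly created boundary divisors. Centres of codimension one are allowed.

**(R4)** [RG, 5.4.3]. Let a coherent sheaf on an integral stack be locally free of rank $n$ on a dense open set. Its $n$-th Fitting ideal is trivial on that set. On any integral birational model where this ideal becomes invertible, the pull-back of the sheaf modulo torsion is locally free.

**(R5)** [Ki, ER]. Let a reductive group $G$ act linearly on a projective space $\mathbb P$ with non-empty stable locus. There is a canonical equivariant morphism $Y\to\mathbb P^{ss}$, with $Y$ smooth, which is an isomorphism over the stable locus. The stack $[Y/G]$ is proper and Deligne–Mumford, with projective coarse space. By canonicity, $Y$ is defined over $k$, and linear actions commuting with $G$ lift to $Y$.

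## 3. Reductive cones

Write $\mathfrak m=A_{>0}$. Let $\varepsilon$ be the Euler derivation, which acts on $A_n$ by $n$. The *standard filtration* on $A[u]$ or $\widehat A[[u]]$ consists of the ideals $F^n$ generated by $A_{\ge n}$.

We use two elementary facts.

**(3.1)** Suppose $v_1,\dots,v_r\in\widehat A[[u]]$ restrict to regular parameters of $\bar k[[u]]$. Then $u\mapsto v$ is a surjective $\widehat A$-endomorphism, hence an automorphism. It preserves all ideals extended from $\widehat A$.

**(3.2)** An ideal of $\widehat A[[u]]$ stable under all $\partial/\partial u_a$ is extended from $\widehat A$. Indeed, if it contains $g$, then it contains $g|_{u=0}=\sum(-u)^\alpha\partial^\alpha g/\alpha!$, and likewise every other coefficient of $g$.

### 3.1. Strata

Let $\rho(x)$ be the dimension of the subspace of the tangent space at $x$ spanned by derivations of the configuration.

For a reductive cone, the derivations of the model $\operatorname{Spec}A\times\mathbb A^r$ are generated by $\mathfrak g$ and the $\partial/\partial u_a$. All elements of $\mathfrak g$ vanish at the vertex, and $\varepsilon$ vanishes nowhere else. Thus $\rho=r$ on $0\times\mathbb A^r$ and $\rho>r$ elsewhere.

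Let $V$ be an open set all of whose points have reductive type. It follows that $V_r=\{\rho=r\}$ is smooth of pure dimension $r$, and that $V_{<r}=\{\rho<r\}$ is closed in $V$. We call the connected components of the $V_r$ *strata*. Their tangent spaces are spanned by the derivations of the configuration.

Equivalence classes are open in $(V_r)_{\bar k}$, and the class of type $(A,r)$ is Galois stable. So one cone $A$ serves for all points of a stratum.

### 3.2. A canonical filtration

**Lemma 1.** *A reductive cone can be regraded so that it remains reductive, $G^0$ is unchanged, and every automorphism of the configuration $\widehat A[[u]]$ preserves the standard filtration.*

*Proof.* Extend scalars to $\bar k$. Let $\mathcal G$ be the automorphism group of the configuration $\widehat A$. The derivations of this configuration form $\widehat{\mathfrak g}=\prod\mathfrak g_n$. Put $\mathfrak n=\prod_{n>0}\mathfrak g_n$.

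The kernel of the action of $G$ on $\mathfrak m/\mathfrak m^2$ is unipotent and normal, hence trivial. So $\mathfrak m/\mathfrak m^2$ is a faithful semisimple $\mathfrak g_0$-module. By Engel's theorem, $\mathfrak n$ is the largest ideal of $\widehat{\mathfrak g}$ acting on it by nilpotent operators. Therefore $\mathcal G$ preserves $\mathfrak n$. It acts on $\mathfrak g_0=\widehat{\mathfrak g}/\mathfrak n$ and on the centre $\mathfrak z$ of $\mathfrak g_0$, which contains $\varepsilon$.

Let $\varepsilon_1\in\mathfrak z$ be in the orbit of $\varepsilon$, so that $\varphi\varepsilon\varphi^{-1}=\varepsilon_1+\eta$ with $\varphi\in\mathcal G$ and $\eta\in\mathfrak n$. Consider the finite-dimensional $\mathcal G$-modules $\mathfrak m/\mathfrak m^2$ and $\mathfrak n/\mathfrak m^N\widehat{\mathfrak g}$ for $N\geq1$. On each of them $\eta$ raises degrees, so $\varepsilon_1$ has the same characteristic polynomial as $\varepsilon$. In particular its eigenvalues there are positive integers.

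Since $\mathfrak z$ is the Lie algebra of a torus acting faithfully on $\mathfrak m/\mathfrak m^2$, the orbit of $\varepsilon$ is finite. Let $\varepsilon'$ be its sum. It is Galois invariant, diagonalizable, and central in $\mathfrak g_0$. It has positive integer eigenvalues on $\mathfrak m$ and on every $\mathfrak g_n$ with $n>0$. It therefore defines a new grading of the cone over $k$, with the same $\mathfrak g_0$, $\mathfrak n$ and $G^0$. We use this grading from now on.

For every $\varphi\in\mathcal G$ we have $\varphi\varepsilon'\varphi^{-1}=\varepsilon'+\eta$ with $\eta\in\mathfrak n$. If $0\neq a\in A_n$, then $\varphi(a)$ is an eigenvector of $\varepsilon'+\eta$ with eigenvalue $n$, so its lowest term has degree $n$. Thus $\mathcal G$ preserves the filtration of $\widehat A$.

Finally, let $\varphi$ be an automorphism of the configuration $\widehat A[[u]]$. Each $F^n$ is stable under all derivations of the configuration, hence so is $\varphi(F^n)$. By (3.2), $\varphi(F^n)$ is extended from $\widehat A$. In particular $\varphi^{\pm1}(F^1)\subset F^1$. By (3.1) we may therefore assume $\varphi(u)=u$. Then $\varphi\bmod(u)$ lies in $\mathcal G$. The extended ideals $\varphi(F^n)$ and $F^n$ agree modulo $(u)$, so they are equal. ∎

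Let $S$ be a stratum of type $(A,r)$, with $A$ graded as in Lemma 1. The standard filtrations in the charts glue to a filtration $F$ near $S$, with $F^n=\mathcal O$ outside $S$. The graded algebra with ideals $(\operatorname{gr}_F\mathcal O;\operatorname{gr}_FI_{Z_i})$ is étale locally $\mathcal O_S\otimes(A;\mathfrak a_i)$. It corresponds to a $G$-torsor on $S$, which we call the *normal torsor*.

### 3.3. Examples

**Monomial cones.** Let $I_0$ be a monomial ideal in a polynomial ring, and let $I_1,\dots,I_m$ be monomial ideals containing it. The module of derivations preserving all $I_l$ is multigraded and contains every $x_i\partial_i$. It is therefore of the form
$$\bigoplus_i K_i\,\partial_i,$$
where $K_i$ is a monomial ideal containing $x_i$ and $I_0$.

Each $K_i$ is stable under these derivations. Indeed, let $\mu\in K_i$ and $\nu\in K_j$. If $j=i$, then $\nu\partial_j\mu\in K_i$ because $\nu\in K_i$. If $j\ne i$, then $\nu\partial_j\mu$ is the coefficient of $\partial_i$ in $[\nu\partial_j,\mu\partial_i]$.

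At a given point of $V(I_0)$, delete from the monomial generators the coordinates that are units. Then set to zero the coordinates lying in $I_0$. Let $x_1,\dots,x_n$ be the remaining coordinates that occur in a minimal generator of some $I_l$. The point has type $(A,r)$, where
$$A=k[x_1,\dots,x_n]/I_0,\qquad I_0\subset(x)^2,\qquad K_1,\dots,K_n\subset(x).$$

Write $i\preceq j$ if $x_j\in K_i$. This is a preorder, by the stability of $K_i$. Give $x_i$ the weight
$$w_i=n+\#\{j:j\preceq i\},\qquad\text{so that}\qquad n<w_i\le2n.$$
A field $x^\alpha\partial_i$ with $x^\alpha\in(x)^2$ has positive degree. A field $x_j\partial_i\in\mathfrak g$ has degree $w_j-w_i\ge0$, with equality exactly when also $j\preceq i$. Hence $A$ is reductive, and **$G^0$ is a product of general linear groups**, one for each equivalence class of the preorder.

**Other examples** ($k=\bar k$). In each class below, nearby points belong to the same class up to smooth factors, or are smooth.

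* *Isolated quasi-homogeneous hypersurface singularities.* By [Sa], we may write the equation as $h=x_1^2+\dots+x_s^2+g(x_{s+1},\dots,x_n)$, of degree $d$, with $w_i<d/2$ for $i>s$. The partial derivatives $h_i$ form a regular sequence. So $\mathfrak g$ is generated by $\varepsilon$ and the fields $h_i\partial_j-h_j\partial_i$, which have degree $d-w_i-w_j\ge0$. Thus $G^0$ is the image of $\mathbb G_m\times SO_s$.
* *Quotient singularities.* Take $A=k[x]^\Gamma$, where the finite linear group $\Gamma$ has no pseudo-reflections and no non-zero fixed vectors. The quotient map is étale in codimension one, so $\mathfrak g$ consists of the invariant vector fields. None has negative degree. The group $G^0$ is the image of the centralizer of $\Gamma$, which is reductive.
* *Generic determinantal cones.* The group $G$ acts faithfully and irreducibly on $A_1$, so it is reductive. The space $\mathfrak g_{-1}$ is a proper invariant subspace of the constant fields, so it is zero.
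* *Essential central hyperplane arrangements in $\mathbb A^n$.* No non-zero constant field is tangent to all hyperplanes. The group $G^0$ preserves each line in a spanning set of lines of $A_1$, so it is a torus.
* *Products.* The derivations of $A\otimes A'$ are $(\mathfrak g\otimes A')\oplus(A\otimes\mathfrak g')$, with degree zero part $\mathfrak g_0\oplus\mathfrak g_0'$.

## 4. Extending torsors

**Proposition 2.** *Let $S$ be a smooth dense open substack of an integral stack $B$. Let $P$ be a torsor on $S$ under a linear algebraic group $G$ with $G^0$ reductive. There are a composite $B_1\to B$ of blow-ups outside $S$ and an integer $e\ge1$ with the following property.*

*Let $B_2\to B_1$ be an isomorphism over $S$, where $B_2$ is smooth and integral and $B_2\setminus S$ is the union of a regular boundary. Then $P$ extends to the stack obtained by taking the $e$-th root of each divisor of that boundary.*

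*Proof.* Embed $G$ in $GL_n$. Embed $GL_n$ as a closed subvariety of $E=\operatorname{End}(k^n)^2$ by $g\mapsto(g,g^{-1})$. Left multiplication by $GL_n$ and right multiplication by $G$ extend to commuting linear actions on the projective completion of $E$.

The points of $GL_n$ are $G$-stable, since their orbits are closed in $E$ and their stabilizers are trivial. So the variety $Y$ of (R5) contains $GL_n$ equivariantly. The normal projective variety $Y/G$ embeds $GL_n$-equivariantly in a projective space [MFK, Corollary 1.6].

By (R4), after a blow-up outside $S$, the vector bundle associated with $P$ extends to $B$. Let $\mathrm{Fr}$ be its frame bundle, and put $Y_B=\mathrm{Fr}\times^{GL_n}Y$. The $G$-equivariant map $P\to\mathrm{Fr}\to Y_B$ gives a section
$$\sigma:S\to[Y_B/G]$$
which pulls the torsor $Y_B\to[Y_B/G]$ back to $P$. It suffices to extend $\sigma$.

The bundle $\mathrm{Fr}\times^{GL_n}(Y/G)$ is closed in a projective bundle over $B$. So the section of it induced by $\sigma$ is given over $S$ by a rank one quotient of a vector bundle. Extend this to a coherent quotient on $B$ and apply (R4). We obtain $B_1$, over which this induced section extends.

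Let $e$ be a common multiple of the orders of the stabilizers of $[Y/G]$. Let $O$ be a strict henselization of $B_2$, with boundary equations $u_1,\dots,u_l$, and put $u=\prod u_a$. The bundle $\mathrm{Fr}$ is trivial over $O$. Étale locally on $Y/G$, we have $[Y/G]=[\operatorname{Spec}\Theta/\Gamma]$ for a stabilizer group $\Gamma$ [AV, Lemma 2.2.3]. Thus $\sigma$ gives a $\Gamma$-torsor over $O[1/u]$ with an equivariant map to $\operatorname{Spec}\Theta$.

Put $O'=O[u_1^{1/e},\dots,u_l^{1/e}]$. By Abhyankar's lemma [SGA1, XIII, §5], the $\Gamma$-torsor becomes trivial over $O'[1/u]$. We get a homomorphism $\Theta\to O'[1/u]$ sending $\Theta^\Gamma$ into $O$. Since $\Theta$ is integral over $\Theta^\Gamma$ and $O'$ is normal, its image lies in $O'$.

So $\sigma$ extends étale locally on the root stack. That stack is normal and the target has finite diagonal. Hence the local extensions are unique up to unique isomorphism, and they glue. ∎

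## 5. Realizing an extension of the normal cone

**Proposition 3.** *Let $\mathbf X$ be a configuration and $\Delta$ an effective Cartier divisor on $X$. Let $B\not\subset\Delta$ be a smooth integral closed substack of dimension $r$, and put $S=B\setminus\Delta$. Let $A$ be any cone, and let $F$ be a filtration by ideals on $X\setminus\Delta$. Assume:*

*(a) $F^n=\mathcal O$ outside $S$, and $S$ is covered by charts in which it is the preimage of $0\times\mathbb A^r$ and $F$ is the standard filtration;*

*(b) $(\operatorname{gr}_F\mathcal O;\operatorname{gr}_FI_{Z_i})$ extends to a graded algebra with ideals $(\mathcal A;\mathcal I_i)$ on $B$ that is étale locally $\mathcal O_B\otimes(A;\mathfrak a_i)$.*

*Then there is a blow-up $X'\to X$, with centre supported in $\Delta$, under which the strict transform of $B$ is isomorphic to $B$, and*
$$\widehat{\mathcal O}_{X',b}\cong\widehat A[[u_1,\dots,u_r]]\qquad\text{for all }b\in B.$$
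*This isomorphism identifies $B$ with $V(\mathfrak m)$, and the schematic closure of $Z_i\setminus\Delta$ with $V(\mathfrak a_i)$.*

*If $A$ is generated in degree one and $\mathcal A_1$ is the image of $I_B$, one may blow up $I_B+I_\Delta^N$ for any $N\gg0$.*

*Proof.* **Step 1: the centre.** Let $A$ be generated in degrees at most $d$, with $d\ge1$. Replace $\mathcal A_n$ by $\mathcal A_n(-cn\Delta)$ for large $c$, and twist the ideals accordingly. We may then assume that $\mathcal A_n$ lies in the image of $F^n\cap\mathcal O_X$ for $1\le n\le d$.

Let $J_n\subset F^n\cap\mathcal O_X$ be the preimage of $\mathcal A_n$. It is a coherent ideal, equal to $F^n$ outside $\Delta$. We blow up
$$I_\Delta^{Nd}+\sum_{n=1}^d I_\Delta^{N(d-n)}J_n,\qquad N\gg0.$$
In the situation of the last sentence of the proposition, we take $d=1$, $c=0$ and $J_1=I_B$.

It suffices to work on each member $\operatorname{Spec}R$ of a finite affine étale cover on which $\Delta=(t=0)$. Put $\bar R=R/I_B$. Choose generators $x_j$ of the ideals $J_1,\dots,J_d$, and give weight $w_j=n$ to the generators of $J_n$. The centre restricts to $(t^{Nd})$ on $B$. So the strict transform of $B$ is isomorphic to $B$ and lies in the affine chart
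$$R'=R[y_j]\subset R_t,\qquad y_j=x_j/t^{Nw_j}.$$

Let $Q^n\subset R'$ be the ideal generated by the monomials in $y$ of weight at least $n$. By (a), the monomials in $x$ of weight at least $n$ generate $F^n$. This gives the following estimate.

> $(*)$ For a fixed $g\in F^{n+1}$, with $n\ge0$, we have $g/t^{Nn}\in Q^{n+1}$ for all $N\gg0$.

Indeed, write $g=t^{-q}\sum c_\alpha x^\alpha$ with $c_\alpha\in R$ and weights $|\alpha|>n$. Then $g/t^{Nn}=\sum c_\alpha t^{N(|\alpha|-n)-q}y^\alpha$. We will apply $(*)$ to finitely many elements, all independent of $N$.

**Step 2: the associated graded ring.** By $(*)$, $I_B\subset Q^1$. We therefore have graded homomorphisms
$$\bar R[Y_j]\twoheadrightarrow\operatorname{gr}_QR'\longrightarrow\operatorname{gr}_FR_t,\qquad Y_j\mapsto y_j .$$
The kernel of the composite is a finitely generated homogeneous ideal that does not depend on $N$.

Lift a homogeneous generator of degree $n$ to a weighted homogeneous polynomial $p\in R[Y]$. Then $p(x)\in F^{n+1}$, so $p(y)=p(x)/t^{Nn}\in Q^{n+1}$ by $(*)$. Hence the second map is injective. It follows that
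$$Q^n=F^n\cap R',\qquad \operatorname{gr}_QR'=\mathcal A':=\bigoplus_n t^{-Nn}\mathcal A_n .$$
Define the ideals $\mathcal I_i'\subset\mathcal A'$ by the same rescaling.

**Step 3: an Euler field.** There is a derivation $\xi$ of $R_t$ that preserves each $I_{Z_i}R_t$ and satisfies
$$(\xi-n)F^n\subset F^{n+1}\qquad(n\ge0).$$
By the Leibniz rule, it is enough to impose this for $n\le d$. Solutions exist étale locally: take $\varepsilon$ in a chart, and $0$ outside $S$. They form a torsor under a coherent sheaf of derivations. Since $\operatorname{Spec}R_t$ is affine, a global solution exists.

Apply $(*)$ to the following elements:

* $\xi(z)\in F^1$, for $z$ in a finite set of $k$-algebra generators of $R$;
* $\xi(t)/t\in F^1$;
* $\xi(x_j)-w_jx_j\in F^{w_j+1}$.

We obtain $\xi(R)\subset R'$, $\xi(t)\in tR'$, and
$$\xi(y_j)=w_jy_j+\frac{\xi(x_j)-w_jx_j}{t^{Nw_j}}-Nw_j\,y_j\frac{\xi(t)}t\in R'.$$
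So $\xi$ preserves $R'$. By Step 2, $(\xi-n)Q^n\subset Q^{n+1}$.

**Step 4: linearization.** On $R'/Q^n$ we have $\prod_{j<n}(\xi-j)=0$. Thus $\xi$ is diagonalizable there, and its $j$-eigenspace maps isomorphically onto $Q^j/Q^{j+1}$. Since $\xi$ is a derivation, this decomposition is multiplicative. In the limit we obtain
$$\varprojlim R'/Q^n\cong\prod_n\mathcal A_n' .$$
The left side is the $Q^1$-adic completion of $R'$. Every $\xi$-stable ideal $I$ corresponds to the completion of $\operatorname{gr}_QI$.

In particular, $tR'$ corresponds to the ideal generated by the class $\bar t\in\bar R$. Here we use that $\bar t$ is a non-zero-divisor on $\mathcal A'$.

The ideal $I_i'=I_{Z_i}R_t\cap R'$ is also $\xi$-stable. The element $t$ is a non-zero-divisor on $R'/I_i'$, and hence on its completion. Therefore $\bar t$ is a non-zero-divisor on $\mathcal A'/\operatorname{gr}_QI_i'$. By (b), it is also a non-zero-divisor on $\mathcal A'/\mathcal I_i'$. The two ideals agree after inverting $\bar t$, so
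$$\operatorname{gr}_QI_i'=\mathcal I_i'.$$
Completing at $b$ and using (b) proves the proposition. ∎

**Remark 4.** A closed subset $T$ disjoint from $S$ can be added to the list of the $Z_i$, with the unit ideal in $A$. So we may also arrange that the closure of $T\setminus\Delta$ in $X'$ misses $B$.

## 6. Proof of Theorem B

We keep the names $X$ and $Z_i$ for successive models, always taking $Z_i$ to be the schematic closure of $Z_i\cap U$. Each model carries a boundary $(H_j)$ disjoint from $U$, initially empty. Call a point *good* if:

* **(G1)** it is equivalent to a point of $U$;
* **(G2)** the boundary restricts to a regular boundary on its stratum, at that point;
* **(G3)** near the point, $X\setminus U=\bigcup H_j$.

Conditions (G1) and (G3) are open. Given (G1), condition (G2) says that the differentials of the boundary equations are independent on the span of the derivations. This is also open. So the good points form an open set $V\supset U$.

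By (3.1), the conclusion of Theorem B holds at good points. By (G2) and (G3), every stratum of $V$ meets $U$ in a dense open subset.

Order the strata $S_1,\dots,S_p$ of $U$ by non-decreasing dimension. Suppose the closures of $S_1,\dots,S_{a-1}$ lie in $V$. We will modify $X$ outside $V$ so that the closure of $S_a$ also consists of good points. Since $U$ stays dense, all points are good after $p$ such rounds.

**Set-up for one round.** Keep $V$ fixed, and put $r=\dim S_a$. The set $V_{<r}$ is the union of the closures in $X$ of the strata of $U$ of dimension less than $r$. It is therefore closed in $X$.

Let $S$ be the stratum of $V$ containing $S_a$. Let $B$ be its closure in $X^\circ=X\setminus V_{<r}$, so that $B\cap V=S$. It suffices to make all points of the strict transform of $B$ good. We may work on $X^\circ$, because a closed substack of $X^\circ$ disjoint from $V$ is closed in $X$.

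Blowing up $X$ in a centre contained in $B$ induces the blow-up of $B$ in that centre. At each moment, let $\Delta$ be the sum of those $H_j$ that are disjoint from $V$.

**The round.** Let $P$ be the normal torsor of $S$.

1. Blow up $B\setminus S$. Pull back the boundary and append the exceptional divisor. From now on $B\setminus S=B\cap\Delta$ as sets.
2. Perform the blow-ups of Proposition 2 for $P$, pulling back the boundary.
3. Apply (R1) to $B$. This is permitted because the boundary is regular on $S$ by (G2). Now $B$ is smooth and its boundary is regular.
4. Take the $e$-th root of each $H_j$ disjoint from $V$, and replace $H_j$ by its root. The preimage of $B$ is the corresponding root stack of $B$, which is smooth with regular boundary. By Proposition 2, $P$ extends over it.
5. The extended torsor gives hypothesis (b) of Proposition 3. Apply that proposition and pull back the boundary. In Remark 4, take $T$ to be the closure of $X\setminus(U\cup\bigcup H_j)$, which misses $V$ by (G3).

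Every point of $B$ now has the type of the points of $S_a$, which gives (G1). The stratum through such a point is $B$. Step 5 changes neither $B$ nor its boundary, which gives (G2). The choice of $T$ gives (G3). ∎

## 7. Proof of Theorem A

### 7.1. Zariski coordinates

Add the irreducible components of $X$ to the list of the $Z_i$. The configuration remains monomial on $U$, and these components are smooth on $U$.

Cover $U$ by finitely many Zariski open sets, each with an étale map to a monomial configuration. On each of them we have the ideals $K_i$ of §3.3. Add the schematic closures of the $V(K_i)$ to the list as well.

The added ideals are stable under all derivations of the configuration, so the module of derivations is unchanged. In any monomial coordinate system they are stable under all $x_i\partial_i$, and so they are monomial. Thus the enlarged configuration is still monomial on $U$.

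**Lemma 5.** *For the enlarged configuration, assertions (1) and (2) of Theorem A hold at every good point $x'$ of a model that is a scheme.*

*Proof.* The point $x'$ is equivalent to a point in one of the chosen open sets. So $\widehat{\mathcal O}_{x'}\cong\widehat A[[u]]$, where $A=k[x_1,\dots,x_n]/I_0$ is as in §3.3. Each $K_i\widehat A[[u]]$ is generated by an ideal $K_i'$ of the Zariski local ring.

We have $x_i\in K_i\subset(x)$, and the residue field is infinite. So general elements $z_i\in K_i'$ have the same span in the cotangent space as the $x_i$. Choose $v_1,\dots,v_r$ in the Zariski local ring restricting to regular parameters on the stratum. By (G2), they can be chosen to include the equations of the boundary.

Suppose a monomial of $I_l$ is divisible by $x_i$. Replacing one factor $x_i$ by a monomial $\mu\in K_i$ gives a monomial of $I_l$, because $\mu\partial_i$ preserves $I_l$. Repeating this, we see that the substitution $x_i\mapsto z_i$, $u\mapsto v$ maps every $I_l$, including $I_0$, into itself.

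The substitution defines a surjective endomorphism of $\widehat A[[u]]$, hence an automorphism. By Noetherianity it maps each ideal onto itself. Therefore $(z,v)$ defines an étale map of configurations from a Zariski neighbourhood of $x'$ to $\operatorname{Spec}A\times\mathbb A^r$. Locally this map is the restriction of an étale map to $\mathbb A^{n+r}$, which gives the required embedding. ∎

### 7.2. A round with admissible centres

We run the induction of §6 with the same set-up. It remains to carry out one round using only smooth admissible centres.

By (R2) and (R3), we may assume that $B$ is smooth, its boundary is regular, and $B\setminus S=B\cap\Delta$. All the blow-ups below preserve these properties.

**The target cone.** Let $A$ be the monomial cone at a point of $S_a$. A Zariski chart trivializes the normal torsor $P$ on a dense open subset of $S$. Since $S$ is normal, the finite étale cover $P/G^0\to S$ has a section.

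By §3.3 and Lemma 1, $G^0$ is a product of general linear groups. So $P$ is induced by a tuple of vector bundles. By (R4) and (R3), it extends over $B$ after admissible blow-ups.

Proposition 3 now gives an auxiliary model $X^\flat$ of type $(A,r)$ along $B$. We do not perform this blow-up. We only keep the ordinary normal cone
$$(\mathcal A;\mathcal I_i)=(\operatorname{gr}_{I_B}\mathcal O_{X^\flat};\ \operatorname{gr}_{I_B}I_{Z_i^\flat}).$$
It extends the ordinary normal cone along $S$. It is étale locally $\mathcal O_B\otimes(A;\mathfrak a_i)$, where all $x_i$ now have degree one. Put $M=\mathcal A_1$.

**Lattices.** Let $\mathcal N=I_S/I_S^2$. A *lattice* is a coherent $\mathcal O_B$-module of rational sections of $\mathcal N$ that equals $\mathcal N$ on $S$. Both $M$ and the image $\Lambda$ of $I_B/I_B^2$ in the actual model $X$ are lattices. After twisting $\mathcal A_n$ by $-cn\Delta$, we may assume $M\subset\Lambda$. Our aim is to reach $\Lambda=M$.

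Let $X_1,\dots,X_q$ be the components of $X$ containing $B$. They are smooth along $S$ by (G1). Write $M_l\subset\Lambda_l$ for the images of the two lattices among rational sections of the conormal bundle of $S$ in $X_l$.

In the local model, $M$ has basis $x_1,\dots,x_n$, and $M_l$ is its quotient by the variables vanishing on $X_l$. Since $X$ is reduced, no variable vanishes on all components. So $M\to\bigoplus M_l$ is a locally split injection of vector bundles. Consequently,
$$\Lambda_l=M_l\text{ for all }l\quad\Longrightarrow\quad\Lambda=M.\tag{7.1}$$

We use three operations.

**(α) Blow up an admissible centre in $B\setminus S$.** Let $u$ be a local equation of the exceptional divisor. Near the new $B$, its ideal is generated by $I_B/u$. So $\Lambda$ is replaced by $u^{-1}$ times the lattice it generates on the new $B$.

Transform $M$ in the same way, and transform $(\mathcal A;\mathcal I_i)$ by the corresponding pull-back and twist. This preserves the local form of $(\mathcal A;\mathcal I_i)$, the inclusion $M\subset\Lambda$, and any equalities $M_l=\Lambda_l$.

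**(β) Apply (α) $N$ times to each component of $B\cap\Delta$.** Locally such a component has ideal $I_B+(u)$, where $u$ is a boundary equation, and the blow-up adjoins $I_B/u$. So near $B$ the result is the chart $R[I_B/t^N]$ of the blow-up of $I_B+I_\Delta^N$.

**(γ) An elementary transformation inside $X_l$.** Assume that $X_l$ is smooth along $B$. Assume also that $M_l\subset\Lambda_l$ is *diagonal*, meaning that locally $\Lambda_l$ has a basis $x_a$ with
$$M_l=\bigoplus_a\mathcal O_B\,m_ax_a,$$
where the $m_a$ are monomials in the equations of the components of $B\cap\Delta$. Let $C$ be a component of $B\cap\Delta$ along which the determinant $\prod m_a$ vanishes. Let $u$ be the corresponding boundary equation, and put $J=\{a:u\nmid m_a\}$.

The $x_a$ with $a\in J$ span a globally defined subbundle of $\Lambda_l|_C$, namely the saturation of the image of $M_l$.

First blow up $C$. The exceptional divisor in the strict transform of $X_l$ is a projective bundle over $C$, with homogeneous coordinates $[x_a:u]$. Then blow up its linear subbundle
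$$W=\{x_a=0\text{ for }a\in J\}.$$
This centre is smooth. It is admissible, because in the standard charts of the blow-up of $X_l$ it is a coordinate subspace and the boundary divisors are distinct coordinate hyperplanes.

To compute the effect, lift the $x_a$ to $I_B$, and let $z_b$ generate $I_{X_l}$. Together they generate $I_B$. In the $u$-chart of the first blow-up, $W$ has ideal $(u,\ z_b/u,\ x_a/u\ (a\in J))$. After the second blow-up, $B$ is unchanged and again lies in the $u$-chart, where its ideal is generated by
$$z_b/u^2,\qquad x_a/u^2\ \ (a\in J),\qquad x_a/u\ \ (a\notin J).$$

The $z_b$ generate the kernel of $\Lambda\to\Lambda_l$. So the new lattice is $u^{-2}\Lambda'$, where $\Lambda'\subset\Lambda$ is the preimage of
$$\langle x_a\ (a\in J),\ ux_a\ (a\notin J)\rangle\subset\Lambda_l .$$
In particular $M\subset\Lambda'\subset\Lambda$.

Replace $M$ by $u^{-2}M$, and twist $(\mathcal A;\mathcal I_i)$ accordingly. The inclusion $M\subset\Lambda$ and all existing equalities $M_{l'}=\Lambda_{l'}$ persist. The component $X_l$ is still smooth along $B$. The inclusion $M_l\subset\Lambda_l$ is still diagonal, with $m_a$ replaced by $m_a/u$ for $a\notin J$. So the divisor of its determinant has strictly decreased.

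**Completing the round.** For $l=1,\dots,q$ in turn, do the following.

1. By (α), (R3) and (R4), make $\Lambda_l$ locally free.
2. By (α) and (R3), make the ideals of minors of every size of $M_l\to\Lambda_l$ invertible. The inclusion is then diagonal. Indeed, locally one matrix entry divides all the others. Clear its row and column, and repeat with the remaining block, whose ideals of minors are again invertible.
3. Apply (β) with $N\gg0$. By the last sentence of Proposition 3, applied to $X_l$ and $\operatorname{Sym}\Lambda_l$, the component $X_l$ becomes smooth along $B$.
4. Repeat (γ) until $M_l=\Lambda_l$.

By (7.1), we now have $\Lambda=M$. Apply (β) once more with $N\gg0$. The last sentence of Proposition 3 applies to $\mathbf X$ and $(\mathcal A;\mathcal I_i)$. Together with Remark 4, it shows as in §6 that every point of $B$ is good.

This completes the round, and hence the induction. Lemma 5 finishes the proof of Theorem A. ∎

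### 7.3. The semi-snc theorem as a special case

Let $X$ be reduced, let $D=\sum\alpha_iZ_i$ be a Weil $\mathbb Q$-divisor with prime components $Z_i$, and let $U$ be the semi-snc locus. Apply Theorem A, using semi-snc coordinate neighbourhoods as the cover in §7.1. The local equations and the labels $i$ are preserved. Hence
$$\Big(X',\ \sum\alpha_iZ_i'+\sum H_j\Big)$$
is semi-snc.

Moreover, $\bigcup H_j$ is exactly the exceptional set of $f$. Otherwise $f$ would be a local isomorphism at a generic point of some $H_j$. Its image would be a regular codimension one point of $X$ outside $U$, but $(X,D)$ is snc near every such point.

So the displayed pair is the total transform of $(X,D)$, and we recover the main theorem of [BV1]. The same argument applies to the stable-snc locus.

## 8. Reductivity cannot be omitted

Let $k=\bar k$. In $\mathbb A^2_{a,b}\times\mathbb A^2_x\times\mathbb A^2_y$, where $x$ and $y$ are column vectors, let $X$ be the union of the four smooth subvarieties
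$$x=0,\qquad y=0,\qquad y=x,\qquad y=(2+\nu)x,\qquad\text{where}\quad\nu=\begin{pmatrix}a\\ b\end{pmatrix}\begin{pmatrix}b&-a\end{pmatrix}.$$
Any two of them meet exactly in $\mathbb A^2_{a,b}$. On $S=\mathbb A^2_{a,b}\setminus0$, the matrix $\nu$ is locally conjugate to the nilpotent Jordan block.

So every point of $U=X\setminus0$ is either smooth or equivalent to the origin of $C\times\mathbb A^2$, where $C$ is a fixed union of four planes in $\mathbb A^4$. The cone $C$ has no derivations of negative degree. Its group $G^0$ is the centralizer $\mathbb G_m\times\mathbb G_a$ of the Jordan block, which is not reductive.

**Proposition 6.** *There is no proper morphism $X'\to X$ from a Deligne–Mumford stack that is an isomorphism over $U$ and such that every point of $X'$ is equivalent to a point of $U$.*

*Proof.* Suppose $X'$ exists. Its reduced singular locus is smooth. Let $B$ be the component containing $S$. Then $B\to\mathbb A^2$ is proper and birational.

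The coarse space of $B$ is a normal surface. So $H^1(B,\mathcal O_B)$ injects into $H^1(\widetilde B,\mathcal O)$ for a resolution $\widetilde B$ of that surface. The latter group vanishes, since $\widetilde B$ is smooth and is proper and birational over $\mathbb A^2$.

The normal cone along $B$ is an étale locally constant family of four planes. The planes are labelled over $S$, and hence over the normal stack $B$. The first three identify the normal bundle with $\mathcal W\oplus\mathcal W$ for a rank two bundle $\mathcal W$. The fourth is the graph of $2+\nu'$, where $\nu'$ extends $\nu$. By local constancy, $\nu'$ is everywhere nilpotent of rank one.

With $\mathcal L=\ker\nu'=\operatorname{im}\nu'$, we obtain an exact sequence
$$0\to\mathcal L\to\mathcal W\to\mathcal L\to0 .$$
It splits, because $H^1(B,\mathcal O_B)=0$. Over $S$, however, it is the Koszul sequence of $(a,b)$. A splitting of that sequence would extend across the origin and give $1\in(a,b)$, a contradiction. ∎

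Thus coordinate subspaces in Theorem A cannot be replaced by arbitrary linear subspaces, even if stacks are allowed.
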